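\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathfrak D}
\newcommand{\T}{\mathcal T}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{Superrigidity of fundamental groups of\\ large random simplicial complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Random simplicial complexes are used to model networks with higher order interactions, and they supply topology and group theory with generic examples. The two best known models are the 2-complexes of Linial and Meshulam \cite{LM} and the clique complexes studied by Kahle \cite{Ka}. Costa and Farber \cite{CF1} placed both in a single family, in which simplexes of dimension $i$ are added with probability $p_i=n^{-\alpha_i}$. See \cite{BF,Ko} for recent work on this family.

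The fundamental group of such a complex $Y$ passes through three phases \cite{CF1,CF2}. It is trivial if $\alpha_0+3\alpha_1+2\alpha_2<1$ and free if $\alpha_0+2\alpha_1+\alpha_2>1$. In the intermediate domain
\begin{equation}\label{domain}
\D:\qquad \alpha_0+2\alpha_1+\alpha_2\;<\;1\;<\;\alpha_0+3\alpha_1+2\alpha_2
\end{equation}
it is a nontrivial hyperbolic group. For the two classical models this was first shown by Babson, Hoffman and Kahle \cite{BHK} and by Babson \cite{Ba}. Kazhdan's property (T) for random groups and complexes is studied in \cite{Zu,HKP,Op2}.

These results describe features shared by almost all the groups in question. One would also like to know how the groups differ from each other, and which other groups resemble them. Questions of this kind have accompanied random groups from the start, see \cite{Gr,Ol}. The closest earlier answers concern isomorphisms. Kapovich, Schupp and Shpilrain \cite{KSS} proved isomorphism rigidity for generic one-relator groups. Dahmani, Guirardel and Przytycki \cite{DGP} showed that random groups in the density model do not split, so that their outer automorphism groups are finite.

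We work with a much coarser relation, Gromov's \emph{measure equivalence} \cite{Gr}. It contains commensurability, and it identifies any two lattices in the same locally compact group. A group is \emph{measure equivalence superrigid} if every countable group measure equivalent to it is isomorphic to it up to finite index and finite kernels. Following the work of Furman on higher rank lattices \cite{Fu1}, superrigidity was proved for mapping class groups \cite{Ki}, for ${\rm Out}(F_N)$ \cite{GH} and for generalised Higman groups \cite{HH}. For lattices in real hyperbolic spaces there is rigidity under an integrability assumption \cite{BFS}. As far as we know, no infinite hyperbolic group has been shown to be superrigid.

In this paper we prove that $G=\pi_1(Y)$ is superrigid throughout $\D$, with probability tending to one. Firstly, we classify all measurable cocycles of $G$ with values in $G$, over all probability measure preserving actions and with no integrability assumption. In the ergodic case each of them is cohomologous to the identity or to a cocycle with finite image (Theorem \ref{cocycle}). Secondly, a countable group is measure equivalent to $G$ only if it maps to $G$ with finite kernel and image of finite index (Theorem \ref{ME}). Thirdly, the fundamental groups of two independent random complexes are not measure equivalent, even if the parameters are the same. It follows that ${\rm Out}(G)=1$, and that every free aperiodic action of $G$ is determined by its von Neumann algebra. Trivial groups and free groups are measure equivalent to groups of many kinds, and we make no claim on the boundary of $\D$.

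The proof studies a cocycle as a random map between universal covers. Expansion of the links lets us assume that many links are mapped into bounded balls. Sparsity of the target then shows that geodesics between the images of adjacent vertices of a link must pass by a bounded list of vertices. Finally, a spectral inequality turns these lists into an invariant vector. Several tools are borrowed. The spectral inequality is a version of the method of Garland and \.Zuk \cite{Zu,Op1} and of the estimate for swap walks in \cite{AJT,DD}. The dimension function in \S\ref{secgeo} comes from \cite{SS,Hr}. The counting in \S\ref{secclosed} is in the spirit of \cite{BHK,Ol}, and the passage from cocycles to measure equivalence is Furman's \cite{Fu1}.

We use the following notations. A statement holds \emph{a.a.s.} if its probability tends to $1$ as $n\to\infty$. Constants may depend on the exponents $\alpha_i$ but not on $n$. The universal cover of $Y$ is $\tilde Y$, and the \emph{type} of a vertex of $\tilde Y$ is its image in $Y$. For a subcomplex $U\subset Y$, the symbol $\tilde U$ denotes its \emph{full preimage} in $\tilde Y$. The subcomplex induced on a vertex set $A$ is $Y[A]$. Chains have coefficients in $\mathbb Z/2$ and are identified with their supports.

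\section{Multi-parameter random complexes}\label{secmodel}

\subsection{The model}

Fix $\alpha=(\alpha_0,\alpha_1,\alpha_2)\in\D$ with $\alpha_i\ge0$, and put $p_i=n^{-\alpha_i}$. Keep each of $n$ vertices with probability $p_0$. Mark each pair of the remaining vertices with probability $p_1$ and each triple with probability $p_2$, all independently. Marked pairs and triples are called \emph{cells}. The complex $Y$ consists of the remaining vertices, the marked pairs, and those marked triples whose three pairs are marked. This is the 2-skeleton of the complex of \cite{CF1}; higher simplexes do not affect $G=\pi_1(Y)$. Put
$$m=np_0p_1,\qquad q=p_1p_2,\qquad \lambda=(mq)^{-1/3}.$$
By (\ref{domain}), $mq$ is a positive power of $n$. Fix an integer $j$ with $n\lambda^{2j}\to0$.

We use the following result of Costa and Farber \cite{CF2}.

\begin{theorem}\label{iso}
There is a constant $K$ such that a.a.s. $Y$ is connected, $G\ne1$, and every null-homotopic edge loop of length $\ell$ bounds a simplicial disc with at most $K\ell$ triangles.
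\end{theorem}

Hence the path metric $d$ on the vertices of $\tilde Y$ is $\delta$-hyperbolic for an integer $\delta$ depending only on $K$, see \cite[III.H]{BH}. With $(y|y')_o=\frac12(d(o,y)+d(o,y')-d(y,y'))$, this means that
\begin{equation}\label{hyp}
(y|y'')_o\ge\min\{(y|y')_o,(y'|y'')_o\}-\delta.
\end{equation}
Equivalently, $d(y_1,y_2)+d(y_3,y_4)$ exceeds the larger of the two other such sums by at most $2\delta$.

\subsection{Links}

Given the neighbours of a vertex $v$, the link $\lk(v)$ is an Erd\H os--R\'enyi graph with edge probability $q$, compare \cite[Lemma 3.1]{CF1}. By \cite{HKP}, when $mq$ is a positive power of $m$, the nontrivial eigenvalues of the random walk on such a graph are $O((mq)^{-1/2})$ in absolute value, with superpolynomially small failure probability. Together with Chernoff's bound this gives the following facts, a.a.s. Every link has $(1+o(1))m$ vertices, all of degree $(1+o(1))mq$, and its nontrivial eigenvalues lie in $[-\lambda,\lambda]$. If $\alpha_1>0$, any two vertices of $Y$ have $o(m)$ common neighbours. Also $Y$ has bounded diameter, its 1-skeleton being a random graph of polynomial degree.

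Let $\mu$ be the stationary probability measure on the vertices of a link, and let $(a,b)$ be a uniformly random oriented edge of the link. For Hilbert space valued functions $u,u'$,
\begin{equation}\label{linkmix}
\big|\E\langle u(a),u'(b)\rangle-\langle\E u,\E u'\rangle\big|\le\lambda\,\|u-\E u\|_{L^2(\mu)}\,\|u'-\E u'\|_{L^2(\mu)}.
\end{equation}
We identify the link of a vertex of $\tilde Y$ with the link of its type.

\subsection{Sparsity}

Put
$$\beta_i=\frac{\alpha_i}{3\alpha_1+2\alpha_2}\quad(i=1,2),\qquad 1+2\epsilon=\frac{3\alpha_1+2\alpha_2}{1-\alpha_0}.$$
Then $3\beta_1+2\beta_2=1$ and $\epsilon>0$. Let $\beta$ be the smallest nonzero $\beta_i$. Give a marked pair the weight $\beta_1$ and a marked triple the weight $\beta_2$. We write $\omega(\T)$ for the total weight of a set of cells $\T$, and $\omega(S)$ for the total weight of the cells contained in a vertex set $S$. Define
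$$w(S)=|S|-(1+\epsilon)\,\omega(S).$$
This function is submodular.

\begin{lemma}\label{sparse}
For each fixed $N$, a.a.s. every vertex set $S$ with $|S|\le N$ satisfies $w(S)\ge \epsilon_0|S|$, where $\epsilon_0=\epsilon/(1+2\epsilon)$.
\end{lemma}

\begin{proof}
The expected number of copies of a configuration of cells with $s$ vertices and weight $\omega$ is $O(n^{(1-\alpha_0)(s-(1+2\epsilon)\omega)})$. So a.a.s. $(1+2\epsilon)\omega(S)\le|S|$ whenever $|S|\le N$.
\end{proof}

From now on $Y'$ is either $Y$ itself or an independent random complex with a parameter $\alpha'\in\D$. We put $G'=\pi_1(Y')$ and let $Z$ be the vertex set of $\tilde Y'$, with its path metric. The symbols $m,q,\lambda,j,\mu$ always refer to $Y$. The symbols $K,\delta,\beta_i,\epsilon,\omega,w$ and the word ``cell'' refer to $Y'$. We assume that $n$ is large and that the statements above hold.

\section{Expansion of links}

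\subsection{A mixing inequality}

Let $(v,a,b)$ be a uniformly random ordered triangle of $Y$. Its law is symmetric, and given $v$ the pair $(a,b)$ is a uniformly random oriented edge of $\lk(v)$. A $G$-invariant function of an ordered triangle of $\tilde Y$ descends to $Y$, and $\E$ denotes its mean.

Let $G$ act unitarily on a Hilbert space $\mathcal H$. For equivariant maps $\varphi$ from the vertices and $\psi$ from the oriented edges of $\tilde Y$ to $\mathcal H$, put $\|\varphi\|^2=\E\|\varphi(v)\|^2$ and $\|\psi\|^2=\E\|\psi(a,b)\|^2$. The constant equivariant maps correspond to the invariant vectors.

\begin{lemma}\label{mix}
If $\varphi$ is orthogonal to all constant equivariant maps, then
$$|\E\langle\varphi(v),\psi(a,b)\rangle|\le3\lambda\|\varphi\|\,\|\psi\|.$$
\end{lemma}

\begin{proof}
Let $(P\varphi)(v)$ be the $\mu$-average of $\varphi$ over $\lk(v)$. This is a self-adjoint contraction. For any equivariant $\varphi$, apply (\ref{linkmix}) in $\lk(v)$ and average over $v$:
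$$|\langle\varphi,(P-P^2)\varphi\rangle|\le\lambda\langle\varphi,(1-P^2)\varphi\rangle.$$
So each point $s\neq1$ of the spectrum has $|s|\le\lambda(1+s)\le2\lambda$. The fixed vectors of $P$ are the constant maps, since $\tilde Y$ is connected and each edge lies in a triangle. Hence $\|P\varphi\|\le2\lambda\|\varphi\|$ under our assumption. Now condition on $a$, and apply (\ref{linkmix}) in $\lk(a)$ to $v\mapsto\varphi(v)$ and $b\mapsto\psi(a,b)$. The result is the bound $\|P\varphi\|\|\psi\|+\lambda\|\varphi\|\|\psi\|$.
\end{proof}

The spectral gap of $P$ shows, as in \cite{Zu}, that $G$ has property (T).

\subsection{Mapping a link to a hyperbolic space}

\begin{lemma}\label{walk}
Let $\kappa>0$ be fixed, and let $F$ consist of a proportion at least $\kappa$ of the oriented edges of a link. Then there are a vertex $a_0$ and a set $S_0$ with $\mu(S_0)\ge\kappa^{2j}/2$ such that each $a\in S_0$ ends a walk $a_0,b_1,a_1,\dots,b_j,a_j=a$ with all $(a_{i-1},b_i)$ and $(a_i,b_i)$ in $F$.
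\end{lemma}

\begin{proof}
We use the inequality of Blakley and Roy \cite{BR}. Put $(Tu)(a)=\E[1_F(a,b)u(b)\mid a]$. The stationary walk of length $2j$ has the required form with probability
$$\langle1,(TT^*)^j1\rangle\ge\|T^*1\|^{2j}\ge\kappa^{2j}.$$
So the same bound holds for some starting point $a_0$. Since $n\lambda^{2j}\to0$, the law of the endpoint of the walk from $a_0$ is at most $2\mu$.
\end{proof}

\begin{lemma}\label{jung}
There are constants $\eta\in(0,10^{-3})$ and $K_1$ with the following property. Let points $y_a\in Z$ be indexed by the vertices of a link, and let $r\ge0$. Suppose that $d(y_a,y_b)\le r$ for all but a proportion $2\eta$ of the edges $ab$. Then some ball of radius $r/2+K_1$ contains $y_a$ for a set of $a$ of measure at least $9/10$.
\end{lemma}

\begin{proof}
Put $s=2\delta+1$, $K_1=3s+4j\delta$ and $\kappa_0=200^{-2j}/2$. Choose $\eta$ with $3\eta(s+1)/\kappa_0<1/10$. Call an edge $ab$ \emph{short} if $d(y_a,y_b)\le r$. Let $o\in Z$ minimise
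$$R(o)=\sum_a\mu(a)\max\{d(o,y_a)-r/2,\,0\}.$$
Suppose that $S=\{a: d(o,y_a)>r/2+K_1\}$ has measure greater than $1/10$. By (\ref{linkmix}), the short edges inside $S$ form a proportion at least $1/200$ of all edges. Lemma \ref{walk}, applied to them, gives $a_0\in S$ and $S_0\subset S$ with $\mu(S_0)\ge\kappa_0$. Let $B$ be the set of vertices having no short edge to $S_0$. Again by (\ref{linkmix}), $\mu(B)\le3\eta/\kappa_0$.

Let $o'$ be the point at distance $s$ from $o$ on a geodesic to $y_{a_0}$. Consider $b\notin B$ with $d(o,y_b)>r/2-s$. There is a walk of $2j+1$ short edges from $a_0$ to $b$ whose other vertices are in $S$. The Gromov product at $o$ of the points at the two ends of each of these edges is at least $(K_1-s)/2$. By (\ref{hyp}), $(y_{a_0}|y_b)_o\ge s$. Therefore $(o'|y_b)_o\ge s-\delta$, that is,
$$d(o',y_b)\le d(o,y_b)-1.$$
Thus, on moving from $o$ to $o'$, no term of $R$ with $b\notin B$ increases, and the terms with $b\in S\setminus B$ decrease by at least $\mu(b)$. We obtain $R(o')-R(o)\le s\mu(B)-(1/10-\mu(B))<0$, a contradiction.
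\end{proof}

\subsection{Edges of a link behave like arbitrary pairs}

Fix a vertex $v$ of $Y$. Let $(A_a)_{a\in S}$ be a family of sets of vertices of $Y'$, indexed by a set $S$ of vertices of $\lk(v)$.

\begin{definition}
A pair $\{a,b\}\subset S$ is \emph{$M$-tangled} if there is a set $\T$ of at most $M$ cells, called a witness, such that:
\begin{enumerate}
\item no cell of $\T$ is contained in $A_a$ or in $A_b$;
\item $\omega(\T)>0$, and the cells of $\T$ have altogether at most $\omega(\T)$ vertices outside $A_a\cup A_b$;
\item if $Y'=Y$, neither $ab$ nor $vab$ belongs to $\T$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{transfer}
Fix $M$, $M_1$ and $\xi>0$. A.a.s. the following holds for every $v$ and every family with all $|A_a|\le M_1$. If at most $\xi m^2$ pairs are $M$-tangled, then at most $16M\xi m^2q$ edges of $\lk(v)$ are $M$-tangled.
\end{lemma}

\begin{proof}
Fix $v$, and condition on the vertex sets and on the neighbours of $v$. There are $\exp(O(m\log n))$ families, and $m\log n=o(m^2q)$. If $Y'$ is independent of $Y$, we condition on $Y'$ as well and apply Chernoff's bound and the union bound.

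For $Y'=Y$ we expose the randomness in two rounds. Let $\mathcal R$ be an independent random set of pairs of neighbours of $v$, containing each pair with probability $1/(2M)$. Reveal $\mathcal R$ and all the marks except those of $ab$ and $vab$ for $ab\in\mathcal R$. For a given family, let $\mathcal B$ be the set of pairs of $\mathcal R$ that have a witness consisting of revealed cells. This set is now determined, and its elements are edges of $\lk(v)$ independently with probability $q$. So the following event has probability $\exp(-\Omega(m^2q))$:
\begin{center}
($*$) for some family, $|\mathcal B|\le\xi m^2$ and $\mathcal B$ contains more than $2\xi m^2q$ edges of $\lk(v)$.
\end{center}

Now fix an outcome of all the marks for which some family violates the lemma at $v$. Let $t>16M\xi m^2q$ be its number of tangled edges, and choose a witness for each. A tangled edge $ab$ lies in $\mathcal B$ if $\mathcal R$ contains $ab$ and avoids at most $M$ specified pairs. By condition 3 these pairs differ from $ab$, so this has probability at least $1/(4M)$ over the choice of $\mathcal R$. Hence, with probability at least $1/(8M)$, the set $\mathcal B$ contains at least $t/(8M)$ edges, and ($*$) occurs. The lemma therefore fails at $v$ with probability at most $8M\exp(-\Omega(m^2q))$. We sum over $v$.
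\end{proof}

\section{Closed subcomplexes}\label{secclosed}

\begin{definition}
A subcomplex $U\subset Y'$ is \emph{$M$-closed} if every subcomplex $Q\subset Y'$ with at most $M$ simplexes satisfies
$$f_0\ge\beta_1f_1+\beta_2f_2,\quad\text{with strict inequality if }f_2>0.$$
Here $f_i$ is the number of $i$-simplexes of $Q$ that are not in $U$.
\end{definition}

\begin{lemma}\label{convex}
Let $U$ be $7k$-closed, and let $z$ be a chain of at most $k$ triangles of $\tilde Y'$, none of them in $\tilde U$.

(A) If $\partial z$ lies in $\tilde U$, then $\partial z=0$.

(B) If $\gamma$ is a geodesic and $\partial z+\gamma$ lies in $\tilde U$, then $\gamma$ has no edge outside $\tilde U$.
\end{lemma}

\begin{proof}
For a nonzero subchain of $z$, let $\bar z$ be the complex it generates, and let $f_i$ count the $i$-simplexes of $\bar z$ outside $\tilde U$. Distinct lifts of a simplex are disjoint. So for each $l\ge1$ the simplexes of $Y'$ with at least $l$ lifts in $\bar z$ form a subcomplex. Summing the defining inequalities for these subcomplexes gives
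\begin{equation}\label{up}
f_0-\beta_1f_1-\beta_2f_2>0.
\end{equation}
We compare this with the relative Euler characteristic $\chi=f_0-f_1+f_2$ of $(\bar z,\bar z\cap\tilde U)$. Since $3\beta_1+2\beta_2=1$,
\begin{equation}\label{down}
f_0-\beta_1f_1-\beta_2f_2=\chi-\tfrac12(1-\beta_1)(3f_2-2f_1).
\end{equation}

(A) Decompose $z$ into minimal nonzero subchains with boundary in $\tilde U$. Suppose that one of them has nonzero boundary. By minimality its complex is connected and has relative $H_2$ of dimension one. It meets $\tilde U$, so $\chi\le1$. Each edge outside $\tilde U$ lies in at least two of its triangles, and its boundary has at least three edges. Thus $3f_2-2f_1\ge3$, and (\ref{down}) is at most $(3\beta_1-1)/2\le0$. This contradicts (\ref{up}).

(B) Suppose that $\gamma$ has $\ell\ge1$ edges outside $\tilde U$. Discard subchains with boundary in $\tilde U$ until none is left. Then $z\ne0$, and the relative $H_2$ vanishes. Every component of $\bar z$ meets $\tilde U$: otherwise its boundary would be a cycle contained in $\gamma$, hence zero, and it would have been discarded. So $\chi\le0$.

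The chain $\partial z+\gamma$ contains a path joining the endpoints of $\gamma$, so it has at least $|\gamma|$ edges. As it lies in $\tilde U$, the chain $\partial z$ has at least $\ell$ edges in $\tilde U$. Counting incidences of edges and triangles, we get $3f_2\ge2(f_1-\ell)+\ell+\ell=2f_1$. So (\ref{down}) is at most $0$, again contradicting (\ref{up}).
\end{proof}

\begin{lemma}\label{icc}
A.a.s. $G$ is a non-elementary hyperbolic group in which every nontrivial conjugacy class is infinite.
\end{lemma}

\begin{proof}
Take $Y'=Y$. We first show that a finite normal subgroup $N\subset G$ is trivial. It has an orbit of vertices whose diameter is bounded in terms of $\delta$, see \cite[III.$\Gamma$.3]{BH}. Since $N$ is normal and $Y$ has bounded diameter, all its orbits have diameter at most a constant $L_0$.

Suppose that $1\ne h\in N$, and let $G_0$ be the centraliser of $h$, a subgroup of finite index. Choose, $G_0$-equivariantly, a geodesic $\pi_y$ from each vertex $y$ to $hy$. Choose likewise, for each edge $e=yy'$, a chain $F_e$ of at most $K(2L_0+2)$ triangles with boundary $e+he+\pi_y+\pi_{y'}$. For a triangle $t$ of $\tilde Y$, the chain
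$$z_t=t+ht+\sum_{e\subset t}F_e$$
is a cycle with at most $k$ triangles, for a constant $k$. Every edge lies in $(1+o(1))mq$ triangles. Counting in the finite complex $\tilde Y/G_0$, we see that $t\in z_t$ for all but a proportion $o(1)$ of the triangles.

Also all but a proportion $o(1)$ of the triangles of $Y$ are $7k$-closed, a.a.s. Indeed, a triangle is not closed only if it has an extension of bounded size by cells of weight $\omega\ge\beta$ using at most $\omega$ new vertices. The expected number of such extensions is $O(n^{-2\epsilon\beta(1-\alpha_0)})$, and Markov's inequality applies.

Hence some $t\in z_t$ lies over a $7k$-closed triangle $U$. The part of $z_t$ in $\tilde U$ is a nonempty union of disjoint triangles, so it has nonzero boundary. The rest of $z_t$ has the same boundary, contrary to Lemma \ref{convex}(A).

Since $G\ne1$, it follows that $G$ is infinite. Having property (T), it is non-elementary. In a non-elementary hyperbolic group the elements with finite conjugacy class form a finite normal subgroup, and this subgroup is trivial here.
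\end{proof}

\section{Geodesics between the points of a link}\label{secgeo}

The following is the main geometric result of the paper.

\begin{theorem}\label{local}
For all fixed $\kappa>0$ and $L$ there is a constant $N_0$ such that a.a.s. the following holds. Let $v$ be a vertex of $Y$ and let $S$ be a set of vertices of $\lk(v)$ with $\mu(S)\ge\kappa$. Let $y_a\in Z$, $a\in S$, be any points within distance $L$ of a point $o\in Z$. Then there is a set $\Lambda\subset Z$ with $|\Lambda|\le N_0$ such that a proportion at least $\kappa^2/2$ of the edges $ab$ of $\lk(v)$ lie in $S$ and have this property: for every geodesic $\gamma$ from $y_a$ to $y_b$, either

(1) $\gamma$ contains a vertex of $\Lambda$, or

(2) $Y'=Y$, and there is a lift $v'a'b'$ of the triangle $vab$ such that $v'\in\Lambda$ and $a'b'$ is an edge of $\gamma$.
\end{theorem}

\begin{proof}
Let $\gamma_a$ be a geodesic from $o$ to $y_a$. Let $X_a$ be the set of types of its vertices, together with $v$ and $a$ if $Y'=Y$. Then $|X_a|\le L+3$. Put $k=\lceil 4KL\rceil$ and $M=7k$, and choose constants $\xi,J,M_1,\tau>0$, with $J$ an integer, in this order:
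$$\xi=\frac{\kappa^2}{320M},\qquad J\ge\frac{L+3}{\xi\epsilon\beta},\qquad M_1=\frac{(J+1)(L+3)}{\epsilon_0},\qquad\tau=\frac{\kappa^2}{8M_1}.$$
We assume the conclusions of Lemma \ref{transfer} and of Lemma \ref{sparse} with $N=2M_1+3M$.

\medskip
\emph{Step 1: few pairs are tangled.} For a set $B$ of at most $N$ vertices of $Y'$ put
$$D(B)=\min\{w(B'):B\subset B',\ |B'|\le N\}.$$
By Lemma \ref{sparse}, a minimising set has at most $|B|/\epsilon_0$ elements. The function $D$ is monotone. For the sets considered below, adding a vertex raises it by at most $1$.

Let $a_1,a_2,\dots$ be independent samples from $\mu$ conditioned on $S$, and let $D_i=\E D(X_{a_1}\cup\dots\cup X_{a_i})$. The increments $D_{i+1}-D_i$ lie in $[0,L+3]$ for $i\le J+1$. So for some $1\le i\le J$ we have $2D_{i+1}-D_i-D_{i+2}\le(L+3)/J$. We can therefore fix a union $C$ of $i$ of the sets $X_a$ such that
$$\Delta(a,b)=D(C\cup X_a)+D(C\cup X_b)-D(C)-D(C\cup X_a\cup X_b)$$
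has mean at most $(L+3)/J$ for independent samples $a,b$.

Let $A_a$ be a minimising set for $D(C\cup X_a)$, so that $|A_a|\le M_1$. Since $w(A_a\cap A_b)\ge D(C)$, submodularity of $w$ gives $\Delta(a,b)\ge0$. If $\{a,b\}$ is $M$-tangled with witness $\T$, let $B'$ be the union of $A_a$, $A_b$ and the cells of $\T$. Then
$$w(B')\le w(A_a)+w(A_b)-w(A_a\cap A_b)+\omega(\T)-(1+\epsilon)\omega(\T),$$
and so $\Delta(a,b)\ge\epsilon\beta$. By Markov's inequality, two independent samples are tangled with probability at most $\xi$. As $\mu$ is asymptotically uniform, there are at most $\xi m^2$ tangled pairs. By Lemma \ref{transfer}, the tangled edges form a proportion at most $40M\xi=\kappa^2/8$ of the edges of $\lk(v)$.

\medskip
\emph{Step 2: a closed subcomplex for a typical edge.} For a vertex $u$ of $Y'$ let $\mu_u=\mu\{a\in S:u\in A_a\}$, and put $C^*=\{u:\mu_u\ge\tau\}$. Since $\sum\mu_u\le M_1$, we have $|C^*|\le M_1/\tau$. By (\ref{linkmix}), the proportion of edges $ab$ in $S$ with $A_a\cap A_b\not\subset C^*$ is at most
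$$\sum_{u\notin C^*}(\mu_u^2+\lambda\mu_u)\le M_1(\tau+\lambda)=\kappa^2/8+o(1).$$

Call an edge $ab$ in $S$ \emph{good} if it is not tangled and $A_a\cap A_b\subset C^*$. If $Y'=Y$, we require in addition that $a,b\notin C^*$ and, when $\beta_2=0$, that $a$ has no neighbour in $C^*\setminus\{v\}$. These extra conditions exclude a proportion $o(1)$ of the edges, because $\beta_2=0$ implies $\alpha_1>0$. The edges in $S$ form a proportion at least $\kappa^2-\lambda$. So the good edges form a proportion at least $\kappa^2/2$.

Fix a good edge $ab$. Let $U=Y'[A_a]\cup Y'[A_b]$, with the triangle $vab$ and its faces added if $Y'=Y$. In the latter case $a\notin A_b$ and $b\notin A_a$, so $vab$ is the only triangle of $U$ containing $ab$.

We claim that $U$ is $M$-closed. Suppose that $Q$ violates the definition. If $\beta_1f_1+\beta_2f_2>0$, then the edges and triangles of $Q$ outside $U$ form a witness for $ab$, which is impossible. Otherwise $\beta_2=0$ and $Q$ has a triangle outside $U$ with all its edges in $U$. A triangle each of whose edges lies in $A_a$ or in $A_b$ itself lies in one of these sets. So $Y'=Y$, and our triangle is $abu$ with $u\in A_a\cap A_b$ and $u\ne v$. This was excluded.

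\medskip
\emph{Step 3: the list.} Let $\Lambda$ consist of $o$ and the endpoints of all paths from $o$ of length at most $L+3k$ whose vertices have types in $C^*$. A path from $o$ is determined by its sequence of types. So $|\Lambda|\le N_0:=(M_1/\tau+1)^{L+3k}$.

Let $\gamma$ be a geodesic from $y_a$ to $y_b$. By Theorem \ref{iso}, $\gamma+\gamma_a+\gamma_b=\partial F$ for a chain $F$ of at most $k$ triangles. Apply Lemma \ref{convex}, first (B) and then (A), to the part of $F$ outside $\tilde U$. We find that the edges of $\gamma$ lie in $\tilde U$ and that this part of $F$ is a cycle. So we may assume that $F\subset\tilde U$.

Write $F=F_1+F_2+F_3$. Here $F_1$ consists of the triangles over $A_a$, and $F_2$ of the remaining triangles over $A_b$. The chain $F_3$ consists of lifts $v'a'b'$ of $vab$, and is zero when $Y'$ is independent of $Y$. For each lift in $F_3$, the edge $a'b'$ lies in no other triangle of $F$ and is not on $\gamma_a$ or $\gamma_b$. So it is an edge of $\gamma$.

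For a 1-chain $\zeta$, let $[\zeta]$ denote its part over $A_a$. Then
$$\zeta_0:=[\gamma_b]+[\partial F_2]=[\gamma]+\gamma_a+\partial F_1+[\partial F_3].$$
The first expression shows that $\zeta_0$ lies over $A_a\cap A_b\subset C^*$ and has at most $L+3k$ edges. The chain $[\partial F_3]$ consists of the edges $v'a'$. So the second expression shows that $\partial\zeta_0+o$ is supported on the set
$$W=\{\text{vertices of }\gamma\}\cup\{v':v'a'b'\in F_3\}.$$
If $o\notin W$, then $o\in\partial\zeta_0$, and a path in $\zeta_0$ joins $o$ to another point of $\partial\zeta_0$. That point is in $W$. In either case $W$ meets $\Lambda$, which is the assertion.
\end{proof}

\section{Superrigidity of cocycles}

Let $G$ act on a standard probability space $(X,\nu)$, preserving the measure. A \emph{cocycle} is a measurable map $c:G\times X\to G'$ with $c(gg',x)=c(g,g'x)\,c(g',x)$. The cocycles \emph{cohomologous} to $c$ are those of the form $\theta(gx)^{-1}c(g,x)\theta(x)$, where $\theta:X\to G'$ is measurable. Null sets are ignored throughout.

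\begin{theorem}\label{cocycle}
Let $Y$ be a random complex with parameter $\alpha\in\D$. Let $Y'$ be either $Y$ or an independent random complex with parameter $\alpha'\in\D$. Then a.a.s. the following holds for every probability measure preserving action of $G=\pi_1(Y)$ on $X$ and every cocycle $c$ with values in $G'=\pi_1(Y')$. The space $X$ is a countable disjoint union of invariant sets, on each of which either

(A) $c$ is cohomologous to a cocycle with values in a finite subgroup, or

(B) $Y'=Y$ and $c$ is cohomologous to the identity cocycle $(g,x)\mapsto g$.
\end{theorem}

\begin{corollary}
A.a.s. every homomorphism from a finite index subgroup $G_0\subset G$ to $G$ has finite image or is the conjugation by an element of $G$. In particular ${\rm Out}(G)=1$. If $Y'$ is independent of $Y$, every homomorphism $G_0\to G'$ has finite image.
\end{corollary}

To see this, apply the theorem to the induced cocycle on $X=G/G_0$, and restrict to the stabiliser of the base point.

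\begin{example}{\rm
The theorem applies to the Linial--Meshulam complex with $p=n^{-a}$, $1/2<a<1$, and to the clique complex with $p=n^{-a}$, $1/3<a<1/2$.}
\end{example}

A \emph{field} is a measurable map $f$ assigning a point $f(x,v)\in Z$ to each $x\in X$ and each vertex $v$ of $\tilde Y$, such that $f(gx,gv)=c(g,x)f(x,v)$. Since $G$ acts freely on $\tilde Y$, a field may be prescribed arbitrarily on one vertex of each orbit.

Each choice made below depends on finitely many values of a field, which lie in the countable set $Z$. We make it for one representative of each orbit and transport it by $c$. It is then measurable and equivariant. We usually omit $x$ from the notation, and $\PP$ refers to a $\nu$-random point $x$ together with the random triangle $(v,a,b)$.

\begin{lemma}\label{bounded}
There are constants $\kappa>0$ and $L$ with the following property. For every action and every cocycle, after replacing $X$ by an invariant subset of positive measure and normalising, there is a field $f$ such that, with probability at least $\kappa$, some ball of radius $L$ contains $f(a)$ for a set of $a\in\lk(v)$ of measure at least $\kappa$.
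\end{lemma}

\begin{proof}
Take $\eta$ and $K_1$ from Lemma \ref{jung}. Let $r\ge0$ be the least integer such that, on some invariant subset of positive measure, some field $f$ satisfies
$$\PP\big(d(f(a),f(b))>r\big)\le\eta.$$
Such integers exist, as distances are finite. Pass to this subset. Shrinking it further, we may assume that the conditional probability $p(x)$ of the displayed event, given the $\sigma$-algebra of invariant sets, is at most $\eta$ everywhere.

Let $\psi(a,b)\in L^2(X)$ be the indicator of this event, and let $\varphi(v)$ be its average over the edges of $\lk(v)$. The projection of $\varphi$ to the constant maps is $p$. By Lemma \ref{mix},
$$\|\varphi-p\|^2=\E\langle\varphi(v)-p,\psi(a,b)\rangle\le3\lambda\|\varphi-p\|.$$
So $\varphi(v)\le2\eta$ with probability $1-o(1)$. Here and below $o(1)$ is uniform in the action and the cocycle. Lemma \ref{jung} now provides a field $f'$ of centres such that, with probability $1-o(1)$, the set
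$$N_a=\{v\in\lk(a):d(f(v),f'(a))\le r/2+K_1\}$$
has measure at least $9/10$.

Call $v$ an \emph{apex} of the edge $ab$ if $vab$ is a triangle. The apexes of $ab$ are the neighbours of $b$ in $\lk(a)$. By the spectral gap of $\lk(a)$, with probability $1-o(1)$ at least $4/5$ of the apexes of $ab$ lie in $N_a$. The same holds for $N_b$, and then at least $3/5$ lie in $N_a\cap N_b$. By the minimality of $r$, we have $d(f'(a),f'(b))\ge r$ with probability greater than $\eta$. Call $ab$ \emph{useful} if it has both properties. This happens with probability at least $\eta/2$.

If $ab$ is useful and $v,v'\in N_a\cap N_b$, the four point form of (\ref{hyp}) gives
$$d(f(v),f(v'))\le2(r/2+K_1)+2\delta-r=2K_1+2\delta.$$
Let $F_a$ be the set of oriented edges $(v,b)$ of $\lk(a)$ such that $ab$ is useful and $v\in N_a\cap N_b$. Its expected proportion is at least $3\eta/10$. So with probability at least $\eta/10$ its proportion is at least $\eta/5$. In that case we apply Lemma \ref{walk} to $F_a$. Each double step of the walk moves $f$ by at most $2K_1+2\delta$. The lemma follows with $L=j(2K_1+2\delta)$ and $\kappa=(\eta/5)^{2j}/2$.
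\end{proof}

\begin{proof}[Proof of Theorem \ref{cocycle}]
We assume the conclusion of Lemma \ref{icc}, and that of Theorem \ref{local} for the constants of Lemma \ref{bounded}. By exhaustion, it is enough to find one invariant set of positive measure on which (A) or (B) holds. Pass to the subset and the field $f$ given by Lemma \ref{bounded}.

When the event of that lemma occurs at $v$, let $\Lambda(v)\subset Z$ be the list given by Theorem \ref{local} for the points $y_a=f(a)$. Otherwise let $\Lambda(v)$ be empty. For each oriented edge with $d(f(a),f(b))\le2L$, choose a geodesic $\gamma(a,b)$ from $f(a)$ to $f(b)$. For the other edges let $\gamma(a,b)$ be empty. With probability at least $\kappa^3/2$, one of the alternatives (1), (2) of Theorem \ref{local} holds for $\Lambda(v)$ and $\gamma(a,b)$.

The group $G$ acts unitarily on $\mathcal H_1=L^2(X\times Z)$ through $g(x,y)=(gx,c(g,x)y)$. Define equivariant maps to $\mathcal H_1$ by
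$$\varphi_1(v)=1\{y\in\Lambda(x,v)\},\qquad\psi_1(a,b)=1\{y\in\gamma(x,a,b)\}.$$
If $Y'=Y$, it also acts on $\mathcal H_2=L^2(X\times G)$ through $g(x,h)=(gx,c(g,x)hg^{-1})$. Define
$$\varphi_2(v)=1\{hv\in\Lambda(x,v)\},\qquad\psi_2(a,b)=1\{h(ab)\text{ is an edge of }\gamma(x,a,b)\}.$$
As $G$ acts freely, $\|\varphi_i\|^2\le N_0$ and $\|\psi_i\|^2\le2L+1$. Alternative (1) says that the functions $\varphi_1(v)$ and $\psi_1(a,b)$ overlap above $x$. Alternative (2) says the same of $\varphi_2(v)$ and $\psi_2(a,b)$, since any two lifts of a triangle differ by a deck transformation. So for $i=1$ or $i=2$,
$$\E\langle\varphi_i(v),\psi_i(a,b)\rangle\ge\kappa^3/4>3\lambda\sqrt{N_0(2L+1)},$$
because $\lambda\to0$. By Lemma \ref{mix}, $\mathcal H_i$ contains an invariant vector $u\ne0$.

Restrict to the invariant set on which $u(x,\cdot)\ne0$. Let $\Phi(x)$ be the finite nonempty set on which $|u(x,\cdot)|$ attains its maximum.

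If $i=1$, then $\Phi(gx)=c(g,x)\Phi(x)$. There are countably many $G'$-orbits of finite subsets of $Z$. So on an invariant set of positive measure $\Phi(x)=\theta(x)\Phi_0$ for a fixed $\Phi_0$. Then $\theta(gx)^{-1}c(g,x)\theta(x)$ lies in the stabiliser of $\Phi_0$, which is finite. This is (A).

If $i=2$, then $\Phi(gx)=c(g,x)\Phi(x)g^{-1}$. Hence the law of $\Phi(x)^{-1}\Phi(x)$ is a conjugation invariant finite measure on the countable set of finite subsets of $G$. Each of its atoms has finitely many conjugates, so equals $\{1\}$ by Lemma \ref{icc}. Thus $\Phi(x)=\{\theta(x)\}$ is a single point, and $c(g,x)=\theta(gx)\,g\,\theta(x)^{-1}$. This is (B).
\end{proof}

\section{Which groups are measure equivalent to $\pi_1(Y)$?}

A \emph{coupling} of two countable groups is a nonzero standard $\sigma$-finite measure space with commuting measure preserving actions of both groups, each of which has a fundamental domain of finite measure. The groups are \emph{measure equivalent} if they admit a coupling.

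\begin{theorem}\label{ME}
Let $Y$ be a random complex with parameter $\alpha\in\D$ and let $G=\pi_1(Y)$. Then a.a.s.:

(A) A countable group $\Gamma$ is measure equivalent to $G$ if and only if there is a homomorphism $\Gamma\to G$ with finite kernel and image of finite index.

(B) If $Y'$ is an independent random complex with parameter $\alpha'\in\D$, possibly equal to $\alpha$, then $\pi_1(Y')$ is not measure equivalent to $G$.
\end{theorem}

An action is \emph{aperiodic} if every finite index subgroup acts ergodically. All mixing actions are aperiodic.

\begin{corollary}\label{W}
A.a.s. the following holds. Let $G\curvearrowright X$ be any free aperiodic probability measure preserving action. Let $\Gamma\curvearrowright X'$ be a free ergodic probability measure preserving action of any countable group. If the actions are orbit equivalent, or if $L^\infty(X)\rtimes G\cong L^\infty(X')\rtimes\Gamma$, then $\Gamma\cong G$ and the actions are conjugate.
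\end{corollary}

\begin{proof}[Proof of Theorem \ref{ME}]
A coupling of $G$ and $G'$ can be written as $X\times G'$, with $X$ of finite measure. Here $G'$ acts by right multiplication, and $G$ acts by $g(x,h)=(gx,c(g,x)h)$ for a cocycle $c$.

Suppose that on an invariant set of positive measure $\theta(gx)^{-1}c(g,x)\theta(x)$ lies in a finite subgroup $G'_0$. Then the points $(x,h)$ over this set with $h\in\theta(x)G_0'$ form a $G$-invariant set of finite positive measure. This is impossible, since $G$ is infinite and has a fundamental domain. So case (A) of Theorem \ref{cocycle} never occurs for a coupling. This proves statement (B).

For $Y'=Y$ it shows that $c(g,x)=\theta(gx)\,g\,\theta(x)^{-1}$ on all of $X$. Using the map $(x,h)\mapsto\theta(x)^{-1}h$, we see that every coupling of $G$ with itself has a $G\times G$-equivariant map to $G$.

The rest of the argument is due to Furman \cite{Fu1}; see also \cite{Ki,BFS}. Let $\Sigma$ be a coupling of $G$ and $\Gamma$. The quotient of $\Sigma\times\Sigma$ by the diagonal action of $\Gamma$ is a coupling of $G$ with itself. So there is a map $F:\Sigma\times\Sigma\to G$ with
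$$F(g_1\gamma x,\,g_2\gamma y)=g_1F(x,y)g_2^{-1}\qquad(g_1,g_2\in G,\ \gamma\in\Gamma).$$
The function $F(x,y)F(y,z)F(x,z)^{-1}$ is invariant under the diagonal action of $\Gamma$ and under the actions of $G$ on $y$ and on $z$. The quotient of $\Sigma^3$ by these actions has finite measure. The action of $G$ on $x$ preserves this measure and conjugates the function. By Lemma \ref{icc}, the function equals $1$ almost everywhere.

Fix a typical $z$ and put $\Phi(x)=F(x,z)$, so that $F(x,y)=\Phi(x)\Phi(y)^{-1}$. The $\Gamma$-invariance of $F$ shows that $\Phi(\gamma x)^{-1}\Phi(x)$ is a constant $\rho(\gamma)$. Then $\rho:\Gamma\to G$ is a homomorphism, and
$$\Phi(g\gamma x)=g\,\Phi(x)\,\rho(\gamma)^{-1}.$$
The set $\Sigma_1=\Phi^{-1}(1)$ is a fundamental domain for $G$, so it has finite positive measure. It is invariant under $\ker\rho$, so this kernel is finite. The map $\Phi$ induces a $G$-map $\Sigma/\Gamma\to G/\rho(\Gamma)$. So $G/\rho(\Gamma)$ carries a finite invariant measure and is finite. This proves the ``only if'' part of (A). For the converse, note that passing to a finite index subgroup or dividing by a finite normal subgroup preserves the measure equivalence class.
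\end{proof}

\begin{proof}[Proof of Corollary \ref{W}]
Popa and Vaes \cite{PV} proved that, for a free ergodic action of a non-elementary hyperbolic group, $L^\infty(X)$ is the only Cartan subalgebra of the crossed product up to unitary conjugacy. By Singer's theorem \cite{Si}, an isomorphism of the crossed products therefore gives an orbit equivalence.

An orbit equivalence gives a coupling $\Sigma$ whose two fundamental domains have equal measure, such that $\Sigma/\Gamma\cong X$ as $G$-spaces and $\Sigma/G\cong X'$ as $\Gamma$-spaces \cite{Fu2}. Take $\Phi$, $\rho$ and $\Sigma_1$ as above. Since $X$ is aperiodic and maps onto $G/\rho(\Gamma)$, the homomorphism $\rho$ is surjective. Hence $\Sigma/\Gamma=\Sigma_1/\ker\rho$, and comparing measures gives $\ker\rho=1$. So $\Sigma_1$ is a fundamental domain for both groups. On it, the induced actions of $\gamma\in\Gamma$ and of $\rho(\gamma)\in G$ are both given by $x\mapsto\rho(\gamma)\gamma x$.
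\end{proof}

\begin{thebibliography}{99}

\bibitem{AJT} V. L. Alev, F. G. Jeronimo, M. Tulsiani, \textit{Approximating constraint satisfaction problems on high-dimensional expanders}, FOCS 2019.

\bibitem{Ba} E. Babson, \textit{Fundamental groups of random clique complexes}, arXiv:1207.5028.

\bibitem{BHK} E. Babson, C. Hoffman, M. Kahle, \textit{The fundamental group of random 2-complexes}, J. Amer. Math. Soc. 24 (2011).

\bibitem{BFS} U. Bader, A. Furman, R. Sauer, \textit{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. 194 (2013).

\bibitem{BF} J. A. Barmak, M. Farber, \textit{Topology of medial regime random simplicial complexes}, arXiv:2608.07969.

\bibitem{BR} G. R. Blakley, P. Roy, \textit{A H\"older type inequality for symmetric matrices with nonnegative entries}, Proc. Amer. Math. Soc. 16 (1965).

\bibitem{BH} M. Bridson, A. Haefliger, \textit{Metric spaces of non-positive curvature}, Springer, 1999.

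\bibitem{CF1} A. Costa, M. Farber, \textit{Large random simplicial complexes, I}, J. Topol. Anal. 8 (2016).

\bibitem{CF2} A. Costa, M. Farber, \textit{Large random simplicial complexes, II; the fundamental group}, J. Topol. Anal. 9 (2017).

\bibitem{DGP} F. Dahmani, V. Guirardel, P. Przytycki, \textit{Random groups do not split}, Math. Ann. 349 (2011).

\bibitem{DD} Y. Dikstein, I. Dinur, \textit{Agreement testing theorems on layered set systems}, FOCS 2019.

\bibitem{Fu1} A. Furman, \textit{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. 150 (1999).

\bibitem{Fu2} A. Furman, \textit{Orbit equivalence rigidity}, Ann. of Math. 150 (1999).

\bibitem{Gr} M. Gromov, \textit{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem{GH} V. Guirardel, C. Horbez, \textit{Measure equivalence rigidity of ${\rm Out}(F_N)$}, arXiv:2103.03696.

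\bibitem{HKP} C. Hoffman, M. Kahle, E. Paquette, \textit{Spectral gaps of random graphs and applications}, Int. Math. Res. Not. (2021).

\bibitem{HH} C. Horbez, J. Huang, \textit{Measure equivalence rigidity among the Higman groups}, arXiv:2206.00884.

\bibitem{Hr} E. Hrushovski, \textit{A new strongly minimal set}, Ann. Pure Appl. Logic 62 (1993).

\bibitem{Ka} M. Kahle, \textit{Topology of random clique complexes}, Discrete Math. 309 (2009).

\bibitem{KSS} I. Kapovich, P. Schupp, V. Shpilrain, \textit{Generic properties of Whitehead's algorithm and isomorphism rigidity of random one-relator groups}, Pacific J. Math. 223 (2006).

\bibitem{Ki} Y. Kida, \textit{Measure equivalence rigidity of the mapping class group}, Ann. of Math. 171 (2010).

\bibitem{Ko} J. V. Kogan, \textit{Collapsibility in multiparametric models of random simplicial complexes}, arXiv:2606.15276.

\bibitem{LM} N. Linial, R. Meshulam, \textit{Homological connectivity of random 2-complexes}, Combinatorica 26 (2006).

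\bibitem{Ol} Y. Ollivier, \textit{A January 2005 invitation to random groups}, Ensaios Matem\'aticos 10, 2005.

\bibitem{Op1} I. Oppenheim, \textit{Local spectral expansion approach to high dimensional expanders, Part I}, Discrete Comput. Geom. 59 (2018).

\bibitem{Op2} I. Oppenheim, \textit{The property (T) threshold for random groups and Banach fixed point properties}, arXiv:2609.21255.

\bibitem{PV} S. Popa, S. Vaes, \textit{Unique Cartan decomposition for ${\rm II}_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. 694 (2014).

\bibitem{SS} S. Shelah, J. Spencer, \textit{Zero-one laws for sparse random graphs}, J. Amer. Math. Soc. 1 (1988).

\bibitem{Si} I. M. Singer, \textit{Automorphisms of finite factors}, Amer. J. Math. 77 (1955).

\bibitem{Zu} A. \.Zuk, \textit{Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. 13 (2003).

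\end{thebibliography}

\end{document}
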